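\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{Localised deformations of general relativistic initial data at and below
critical regularity, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
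\maketitle

\begin{abstract}
We prove the localised deformation theorem of Corvino--Schoen and
Chru\'sciel--Delay at the scale-invariant regularity
$(g,K)\in(L^\infty\cap W^{1,n})\times L^n$, around any background in that class,
in all dimensions $n\ge3$ and without loss of derivatives. We then show that
gluing remains possible below this regularity: the data to be glued need only
have uniformly elliptic metrics and be close to the background in
$W^{1,n-1}\times L^{n-1}$. In dimension three this is the energy class
$H^1\times L^2$, half a derivative below scaling. As an application, every
uniformly elliptic vacuum end with square-integrable $\partial g$ and $K$ and
with timelike ADM four-momentum can be glued to a Kerr end, with no assumption of
continuity, pointwise decay or parity. Smooth data produce smooth data in all
these constructions. We also extend obstruction-free gluing to such ends.
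\end{abstract}

\tableofcontents

\section{Introduction}

The gluing method of Corvino~\cite{Cor} and Corvino and Schoen~\cite{CS} rests on
a surjectivity property of the constraints map. A small source supported in a
domain can be produced by a deformation of the data $(g,K)$ supported in the same
domain, up to a finite-dimensional obstruction given by the Killing initial data
(KIDs). Chru\'sciel and Delay~\cite{CD} established this in a general family of
weighted spaces, and used it to glue asymptotically flat vacuum data to Kerr
data. Their results on compact domains require $k+4$ derivatives of the metric,
with $k>n/2$, and the deformation has two derivatives fewer. They later removed
this loss in H\"older spaces~\cite{CD2}.

The weakest hypotheses known to us are those of Mao, Oh and Tao~\cite{MOT}. Near
the flat data on $\R^3$ they glue in $H^s\times H^{s-1}$ for every $s>3/2$, and
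they point out variants in $B^{3/2}_{2,1}$ and in $W^{s,p}$ with $sp>3$, $p<3$.
They obtain gluing to Kerr for decay rates $r^{-\alpha}$, $\alpha>1/2$, without
parity conditions (compare~\cite{CCI}), and the obstruction-free gluing of Czimek
and Rodnianski~\cite{CR} in the same class. Their linear theory is extended to
general backgrounds in~\cite{IMOT}, where nonlinear applications are announced
for a companion paper which we have not seen; see~\cite{CCN} for hyperbolic
backgrounds. All the spaces of metrics in~\cite{MOT} embed in $C^0\cap W^{1,3}$,
so the smallness required there is at least as strong as smallness in a
scale-invariant norm.

The constraint equations make sense at much lower regularity. It suffices that
$g$ be bounded above and below and that $\partial g$ and $K$ be locally square
integrable; this is the class of Geroch and Traschen~\cite{GT}. If $\partial g$
and $K$ are square integrable at infinity, the ADM four-momentum exists too. Our
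purpose is to show that in dimension three these conditions also suffice for
gluing. For the positive mass theorem at such regularities see~\cite{LLS,LeF},
and for a non-local density theorem in $W^{1,p}$, $p>n$, see~\cite{GH}.

We first prove local surjectivity of the constraints map, modulo KIDs, in the
scale-invariant class $(L^\infty\cap W^{1,n})\times L^n$
(Theorem~\ref{Tdef}). The background is any element of this class, and the
deformation inherits the higher regularity of the data. The exponent $n$ cannot
be lowered in the underlying linear statement. Nevertheless our main result,
Theorem~\ref{Tglue}, glues vacuum data which are close to the background only in
$W^{1,n-1}\times L^{n-1}$. No closeness in $L^\infty$ is assumed. The theorem has
new content for smooth data as well: the glued data are then smooth, while the
hypothesis allows perturbations of large amplitude on small balls. We apply it to
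ends of finite energy, which we glue to Kerr ends (Theorem~\ref{Tkerr}) and to
each other (Theorem~\ref{Tfree}). These two results extend Theorems~1.6 and~1.10
of~\cite{MOT} from $s>3/2$, $\alpha>1/2$ to $s=1$ and borderline integral decay,
and the first removes the differentiability and parity hypotheses from the
existence statement of \cite[Theorem~8.1]{CD}.

The proofs combine three ideas from other sources. The variable
$\det(g)\,g^{ij}$ of Landau and Lifshitz~\cite[\S96]{LL} makes the constraints
semilinear. The theorem of Bourgain and Brezis~\cite{BB} on the equation
$\operatorname{div}Y=f$ supplies bounded corrections, although $W^{1,n}$ does not
embed in $L^\infty$; their solution is not linear in $f$, so we use an iteration
of the type introduced by Graves~\cite{Gra}. Finally we cut the data along a
hypersurface selected by Fubini's theorem, as one does in the theory of harmonic
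maps~\cite{Luc}. On such a hypersurface the exponent $n-1$ is scale-invariant.
Our linear operators are built from Bogovski\u\i's, following the approach
of~\cite{MOT}, and charges are matched by the fixed point argument
of~\cite{Cor,CD}.

Only compact gluing regions are treated. For $n\ge4$ we do not know whether the
exponent $n-1$ can be lowered. Section~\ref{Ssurj} applies without change to
closed manifolds.

\section{The constraints map}\label{Smap}

In this section we put the constraints in semilinear form and fix the function
spaces. Let $M$ be a manifold of dimension $n\ge3$, let $\Lambda\in\R$, and let
$b$ be a smooth reference metric with connection $D$. Norms, integrals and
distributions refer to $b$. The vacuum constraint equations are $\rho=0$, $J=0$,
where
\[
\rho=R(g)-2\Lambda-|K|_g^2+(\tr_gK)^2,\qquad
J^i=-2\nabla_j(K^{ij}-\tr_gK\,g^{ij}).
\]
With $\omega=d\mu_g/d\mu_b$ we set
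\begin{equation}\label{vars}
h^{ij}=\omega^2g^{ij},\quad \kappa^{ij}=\omega(K^{ij}-\tr_gK\,g^{ij}),\quad
u=(h,\kappa),\quad \cC(u)=-(\omega^2\rho,\tfrac12\omega J).
\end{equation}
The determinant of $h$ relative to $b$ is $\omega^{2n-2}$, so $(g,K)\mapsto u$ is
a smooth pointwise bijection onto the pairs with $h$ positive definite.

\begin{lemma}\label{Lsemi}
We have
\[
\cC(u)=\cP u+F(u),\qquad \cP(h,\kappa)=(D_iD_jh^{ij},\,D_j\kappa^{ij}),
\]
where $F(u)$ is a polynomial of degree at most two in $(Dh,\kappa)$, with
coefficients depending smoothly on the point and on $h$. If $b$ is flat and
$\Lambda=0$, it is homogeneous of degree two.
\end{lemma}

\begin{proof}
Differentiation gives
$D_jh^{ij}=\omega^2(g^{ij}g^{kl}-g^{ik}g^{jl})D_jg_{kl}$. On the other hand,
\[
R(g)=(g^{ik}g^{jl}-g^{ij}g^{kl})D_iD_jg_{kl}+g^{ij}\mathrm{Ric}(b)_{ij}
+\text{terms quadratic in }Dg .
\]
Second derivatives therefore cancel in $\omega^2R(g)+D_iD_jh^{ij}$. For the
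momentum constraint,
$\omega\nabla_j(\omega^{-1}\kappa^{ij})=D_j\kappa^{ij}+\Gamma^i_{jk}\kappa^{jk}$,
where $\Gamma=\nabla-D$ is linear in $Dg$.
\end{proof}

We write $E^p(U)=W^{1,p}(U)\times L^p(U)$, and we call $u$
\emph{$\lambda$-elliptic} if $\lambda^{-1}b^{-1}\le h\le\lambda b^{-1}$ almost
everywhere. For such data on a relatively compact set, convergence of $u$ in
$E^p$ is equivalent to convergence of $(g,K)$ in $W^{1,p}\times L^p$. When
$p\ge2$, Lemma~\ref{Lsemi} defines $\cC(u)$ as a distribution. Its value on
$v=(k,\ell)$ in the linear part is
\[
\langle\cP v,\xi\rangle=-\int\big(D_jk^{ij}D_iN+\ell^{ij}D_jY_i\big),
\qquad \xi=(N,Y).
\]
We say that $u$ is \emph{vacuum} if $\cC(u)=0$. By mollification this equation
can be tested against bounded, compactly supported $H^1$ fields, and that class
is preserved under multiplication by $\omega^{\pm1}$. Hence it is equivalent to
the vanishing of the distributions $\rho\,d\mu_g$ and $J\,d\mu_g$, and does not
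depend on $b$.

To preserve ellipticity we use the fibrewise map
\begin{equation}\label{Pi}
\Pi_\lambda(h)=\beta(h)h+(1-\beta(h))b^{-1}.
\end{equation}
Here $0\le\beta\le1$ is a smooth $O(n)$-invariant function on symmetric tensors,
equal to one on the $\lambda$-elliptic ones and supported in the
$2\lambda$-elliptic ones. The map $\Pi_\lambda$ has bounded derivatives, fixes
$\lambda$-elliptic tensors, and has $2\lambda$-elliptic values. Applying it to
smooth approximations shows that $\lambda$-elliptic data in $E^n$ are limits in
$E^n$ of smooth $2\lambda$-elliptic data.

Let $\Omega\subset M$ be a relatively compact connected open set with smooth
boundary. For $s\in\mathbb Z$ and $1<p<\infty$, let $\cW^{s,p}$ be the space of
fields in $W^{s,p}(M)$ supported in $\overline\Omega$, with norm
$\|\cdot\|_{s,p}$. Thus $\cW^{1,p}=W^{1,p}_0(\Omega)$, and $\cW^{-1,p}$ is the
dual of $W^{1,p'}(\Omega)$, where $1/p+1/p'=1$. The space $C_c^\infty(\Omega)$ is
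dense in $\cW^{-1,p}$. Deformations will be taken in
\[
\cE^{s,p}=\cW^{s+1,p}\times\cW^{s,p},\qquad
\cX=\{(k,\ell)\in\cE^{0,n}: k\text{ is continuous}\},
\]
with $\|(k,\ell)\|_\cX=\|k\|_{L^\infty}+\|(k,\ell)\|_{\cE^{0,n}}$. The dual form
of Sobolev's inequality gives, for $n\le p<\infty$,
\begin{equation}\label{sob}
L^n(\Omega)\subset L^{p_*}(\Omega)\subset\cW^{-1,p},\qquad 1/p_*=1/p+1/n .
\end{equation}
In particular $L^{n/2}(\Omega)\subset\cW^{-1,n}$. The embedding
$L^n(\Omega)\subset\cW^{-1,n}$ is compact. For $v\in\cX$ the increment
\[
\cC(u+v)-\cC(u)=\cP v+F(u+v)-F(u)
\]
is an element of $\cW^{-1,n}$ which depends only on $u|_\Omega$ and $v$.

The linearisation of $\cC$ at $u$ is $P_u=\cP+L_u$, where, for $\lambda$-elliptic
$u$,
\begin{equation}\label{AB}
L_u(k,\ell)=A(u)(Dk,\ell)+B(u)k,\qquad
|A(u)|\le C\langle u\rangle,\quad |B(u)|\le C\langle u\rangle^2,
\end{equation}
and $\langle u\rangle=1+|Dh|+|\kappa|$.

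\begin{lemma}\label{Lcont}
On the $\lambda$-elliptic elements of $E^n(\Omega)$, the maps
$u\mapsto A(u)\in L^n$ and $u\mapsto B(u),F(u)\in L^{n/2}$ are continuous. The
operator $L_u:\cX\to\cW^{-1,n}$ is compact, and depends continuously on $u$ in
operator norm.
\end{lemma}

\begin{proof}
A sequence converging in $E^n$ has a subsequence along which $(h,Dh,\kappa)$
converges almost everywhere, with a majorant in $L^n$. Dominated convergence
gives the first claim. By \eqref{sob} the norm of $L_u$ is at most
$C(\|A(u)\|_{L^n}+\|B(u)\|_{L^{n/2}})$. It is therefore a norm limit of operators
of the form \eqref{AB} with bounded coefficients. These map $\cX$ boundedly into
$L^n$, and so are compact.
\end{proof}

\section{Surjectivity theorems}\label{Ssurj}

Here we solve the constraints, up to KIDs, near a $\lambda$-elliptic background
$u_0\in E^n(\Omega)$. We fix an exponent $q\in(n,\infty)$ and put
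$\mu=\eps^{1-n/q}$. The following linear operators are constructed in
Appendix~\ref{Apar}.

\begin{lemma}\label{Lpar}
There is a linear operator $S$ such that
\[
S:\cW^{s-1,p}\to\cE^{s,p},\qquad \cR:=\cP S-\mathrm{Id}:\cW^{s-1,p}\to\cW^{s,p}
\]
are bounded for all $s\in\mathbb Z$ and $1<p<\infty$. For small $\eps>0$ there
are continuous linear maps $I_\eps:\cX\to C_c^\infty(\Omega)$ such that, with $C$
independent of $\eps$,
\begin{equation}\label{moll}
\|I_\eps v\|_\cX+\mu\|I_\eps v\|_{\cE^{0,q}}
+\eps^{-1}\|v-I_\eps v\|_{\cE^{-1,n}}\le C\|v\|_\cX .
\end{equation}
\end{lemma}

The first component of $Se$ need not be bounded when $e\in\cW^{-1,n}$. We replace
it using the main theorem of Bourgain and Brezis~\cite{BB}: \emph{if
$O\subset\R^n$ is a bounded Lipschitz domain and $f\in L^n(O)$ has zero mean,
there is $Y\in C^0(\overline O)\cap W^{1,n}(O)$, vanishing on $\partial O$, with
$\operatorname{div}Y=f$ and $\|Y\|_{L^\infty}+\|Y\|_{W^{1,n}}\le C\|f\|_{L^n}$.}

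\begin{lemma}\label{LBB}
For every $e\in\cW^{-1,n}$ there is $v\in\cX$ with
$\|v\|_\cX+\|\cP v-e\|_{L^n}\le C\|e\|_{-1,n}$.
\end{lemma}

\begin{proof}
We take for $\ell$ the second component of $Se$. It remains to treat the scalar
component $e_0$ of $e$. By a partition of unity we may suppose that $e_0$ is
supported in the closure of one of the coordinate boxes $O\subset\Omega$ of
Appendix~\ref{Apar}. With $\cB$ and $\phi$ as there, $f=\cB e_0$ lies in $L^n(O)$
and $\partial_if^i=e_0-\langle e_0,1\rangle\phi$. For each $i$, the theorem just
quoted solves
\[
\partial_jk^{ij}=f^i-\phi\int f^i
\]
with $\|k\|_{L^\infty}+\|k\|_{W^{1,n}}\le C\|e_0\|_{-1,n}$. Extend $k$ by zero
and symmetrise it; this does not change $\partial_i\partial_jk^{ij}$. Then
$D_iD_jk^{ij}-e_0$ consists of a smooth term and of terms of order at most one in
$k$, all bounded in $L^n$ by $C\|e_0\|_{-1,n}$.
\end{proof}

We define the space of KIDs of $u_0$ on $\Omega$ to be
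\[
\cK=\{\xi\in W^{1,n'}(\Omega):\ \langle P_{u_0}v,\xi\rangle=0\text{ for all }v\in\cX\}.
\]
If $u_0$ is vacuum and smooth on $\overline\Omega$, then $(N,Y)\in\cK$ precisely
when $(\omega N,Y/2)$ is a KID in the usual sense. Indeed, the adjoint operator
has injective symbol~\cite[Section~2]{CD}, so elements of $\cK$ are smooth.
Conversely, KIDs satisfy linear ODEs along curves and so extend smoothly to
$\overline\Omega$.

\begin{prop}\label{Plin}
The space $\cK$ is finite dimensional, and the range of
$P_{u_0}:\cX\to\cW^{-1,n}$ is its annihilator.
\end{prop}

\begin{proof}
Let $e$ run over the unit ball, and take $v$ from Lemma~\ref{LBB}. By
Lemma~\ref{Lcont} the errors $P_{u_0}v-e$ form a relatively compact set. Cover
this set by finitely many balls of radius $1/2$, and let $Z'$ be the span of
their centres. Every $e$ in the unit ball is then within $1/2$ of some
$P_{u_0}v+z$, with $(v,z)$ in a fixed bounded subset of $\cX\times Z'$. Summing a
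geometric series gives $P_{u_0}\cX+Z'=\cW^{-1,n}$. A bounded operator whose range
has finite codimension has closed range, and the result follows.
\end{proof}

Fix a finite-dimensional space $Z\subset C_c^\infty(\Omega)$ such that
$\zeta\mapsto\langle\zeta,\cdot\rangle$ is an isomorphism from $Z$ onto $\cK^*$.
Thus $Z=\{0\}$ if there are no KIDs.

\begin{theorem}\label{Tdef}
Let $u_0\in E^n(\Omega)$ be $\lambda$-elliptic. There are $\delta,C>0$ with the
following property. Suppose that $u$ is $\lambda$-elliptic and that
\[
\|u-u_0\|_{E^n(\Omega)}\le\delta,\qquad e\in\cW^{-1,n},\qquad
\|e\|_{-1,n}\le\tau,\qquad 0<\tau\le\delta .
\]
Then there are $v\in\cX$ and $\zeta\in Z$ such that $u+v$ is $2\lambda$-elliptic
and
\begin{equation}\label{main}
\cC(u+v)-\cC(u)=e+\zeta,\qquad \|v\|_\cX+\|\zeta\|\le C\tau .
\end{equation}
Moreover:
\begin{enumerate}
\item If $(u,e)\in E^q(\Omega)\times\cW^{-1,q}$, one can choose $v$ so that
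$v\in\cE^{s,q}$ for every integer $s\ge0$ for which
$u\in(W^{s+1,q}\times W^{s,q})(\Omega)$ and $e\in\cW^{s-1,q}$. In particular $v$
is smooth on $M$ if $u\in C^\infty(\overline\Omega)$ and
$e\in C_c^\infty(\Omega)$.
\item If $(u,e)$ depends continuously on a parameter in a compact set, then
$(v,\zeta)\in\cX\times Z$ can be chosen to do so too. In the situation of
point~1 the continuity of $(u,e)$ is assumed in $E^q\times\cW^{-1,q}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{Rsharp}
The exponent $n$ cannot be lowered in Proposition~\ref{Plin}. Take flat data near
$0\in\R^n$, a nonzero $N\in C_c^\infty$, and $N_s=N(\cdot/s)$. Then
$|\langle\cP v,(N_s,0)\rangle|\le Cs^{n-2}\|k\|_{L^\infty}$, while the distance
in $W^{1,p'}$ from $N_s$ to the affine functions is of order $s^{n-1-n/p}$.
Letting $s\to0$ shows that
$\cP:(L^\infty\cap W_0^{1,p})\times L^p\to\cW^{-1,p}$ does not have closed range
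for $1<p<n$.
\end{remark}

The proof uses an approximate right inverse which is bounded in the critical norm
and in a subcritical norm simultaneously. Set
$\hat P_u(v,\zeta)=P_uv-\zeta$. By Proposition~\ref{Plin},
$\hat P_{u_0}:\cX\times Z\to\cW^{-1,n}$ is onto; let $C_0$ be such that each $e$
has a preimage of norm at most $C_0\|e\|_{-1,n}$. By Lemma~\ref{Lcont} there is
$\delta_0>0$ such that the same holds for $\hat P_{u_*}$, with constant $2C_0$,
whenever $u_*$ is $2\lambda$-elliptic and $\|u_*-u_0\|_{E^n}\le\delta_0$. By the
Bartle--Graves theorem, in the form \cite[Proposition~7.2]{Mic}, $\hat P_{u_*}$
then has a continuous, possibly nonlinear, right inverse $T$ with
$\|Te\|\le4C_0\|e\|_{-1,n}$. Introduce the norms
\[
|v|_\eps=\|v\|_\cX+\mu\|v\|_{\cE^{0,q}},\qquad
|e|_\eps=\|e\|_{-1,n}+\mu\|e\|_{-1,q},\qquad
|(v,\zeta)|_\eps=|v|_\eps+\|\zeta\| .
\]
When $\eps=0$ all terms containing $\mu$ are omitted, and we put $T_0=T$. For
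$\eps>0$ we put
\begin{equation}\label{Teps}
T_\eps e=(I_\eps\tilde v+Sf,\zeta),\qquad\text{where}\quad
(\tilde v,\zeta)=Te,\quad f=\cP(\tilde v-I_\eps\tilde v).
\end{equation}

\begin{lemma}\label{Ltame}
There is a constant $C_1$, independent of $u_*$, with the following property. If
$u_*$ is as above and is smooth on $\overline\Omega$, then for all sufficiently
small $\eps\ge0$ the map $T_\eps$ is continuous for these norms, and
\[
|T_\eps e|_\eps\le C_1|e|_\eps,\qquad
|\hat P_{u_*}T_\eps e-e|_\eps\le\tfrac14|e|_\eps .
\]
\end{lemma}

\begin{proof}
We may assume $\eps>0$. Write $a=|e|_\eps$ and $d=\tilde v-I_\eps\tilde v$.
Constants $C$ are independent of $\eps$ and $u_*$, whereas $C_*$ may depend on
$u_*$. From \eqref{moll},
\[
\|f\|_{-1,n}\le Ca,\qquad \|f\|_{-2,n}\le C\eps a .
\]
Since $T$ is a right inverse, we also have
\[
f=e+\zeta-L_{u_*}\tilde v-\cP I_\eps\tilde v .
\]
Here $\|L_{u_*}\tilde v\|_{L^n}\le C_*a$. By \eqref{sob} and \eqref{moll}, $f$
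depends continuously on $e$ in $\cW^{-1,q}$, and
$\mu\|f\|_{-1,q}\le(C+C_*\mu)a\le Ca$ once $\eps$ is small. Lemma~\ref{Lpar}
yields
\begin{equation}\label{Sf}
\|Sf\|_{\cE^{0,n}}+\eps^{-1}\|Sf\|_{\cE^{-1,n}}+\mu\|Sf\|_{\cE^{0,q}}\le Ca .
\end{equation}
Morrey's inequality on balls of radius $\eps$ reads
\[
\|k\|_{L^\infty}\le C\big(\eps^{-1}\|k\|_{L^n}+\mu\|k\|_{W^{1,q}}\big).
\]
Applied to the first component of $Sf$, it gives $|Sf|_\eps\le Ca$. Together with
\eqref{moll} this proves the first estimate. Finally,
\[
\hat P_{u_*}T_\eps e-e=P_{u_*}(Sf-d)=\cR f+L_{u_*}(Sf-d).
\]
The operator $L_{u_*}$ has smooth coefficients, and so maps $\cE^{s,n}$ to
$\cW^{s,n}$. By \eqref{moll} and \eqref{Sf}, the right-hand side is bounded by
$C_*\eps a$ in $\cW^{-1,n}$ and by $C_*a$ in $L^n\subset\cW^{-1,q}$. Its norm
$|\cdot|_\eps$ is at most $C_*(\eps+\mu)a$, which is at most $a/4$ for small
$\eps$.
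\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdef}]
Let $\tilde u$ and $u_*$ be $2\lambda$-elliptic and within distance one of $u_0$
in $E^n$. By \eqref{AB},
$\|B(\tilde u)\|_{L^{q_*}}\le C\|\langle\tilde u\rangle\|_{L^n}
\|\langle\tilde u\rangle\|_{L^q}$, and likewise for $u_*$. H\"older's inequality
and \eqref{sob} then give
\begin{multline}\label{nonlin}
|(L_{\tilde u}-L_{u_*})w|_\eps\le C_2\Big\{\|A(\tilde u)-A(u_*)\|_{L^n}
+\|B(\tilde u)-B(u_*)\|_{L^{n/2}}\\
+\mu\big(1+\|\tilde u\|_{E^q}+\|u_*\|_{E^q}\big)\Big\}\,|w|_\eps ,
\end{multline}
with $C_2$ independent of $\eps$, $\tilde u$ and $u_*$. Using Lemma~\ref{Lcont},
choose $\delta_1\le\min(1,\delta_0)$ so that the first two terms in braces add up
to at most $(8C_1C_2)^{-1}$ when $\tilde u$ and $u_*$ are within $\delta_1$ of
$u_0$. Fix a smooth $u_*$ of this kind.

For the general statement take $\eps=0$. For point~1 take $\eps>0$ so small that
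Lemma~\ref{Ltame} applies and
\[
\mu\|e\|_{-1,q}\le\tau,\qquad \mu\big(1+\|u\|_{E^q}+\|u_*\|_{E^q}\big)\le\tau .
\]
In both cases $|e|_\eps\le2\tau$. If $\delta$ is small enough, independently of
$\eps$, then $|v|_\eps\le4C_1\tau$ implies that $u+v$ is $2\lambda$-elliptic and
within $\delta_1$ of $u_0$, and that the last term in braces is at most
$(8C_1C_2)^{-1}$ for $\tilde u=u+v$. Hence
\begin{equation}\label{small}
|(L_{u+v}-L_{u_*})w|_\eps\le(4C_1)^{-1}|w|_\eps
\qquad\text{whenever } |v|_\eps\le4C_1\tau .
\end{equation}
Starting from $(v_0,\zeta_0)=0$, define
\[
e_j=e+\zeta_j-\{\cC(u+v_j)-\cC(u)\},\qquad
(v_{j+1},\zeta_{j+1})=(v_j,\zeta_j)+T_\eps e_j .
\]
With $w_j=v_{j+1}-v_j$ we have
\[
e_{j+1}=e_j-\hat P_{u_*}T_\eps e_j-\int_0^1(L_{u+v_j+sw_j}-L_{u_*})w_j\,ds .
\]
Lemma~\ref{Ltame} and \eqref{small} show inductively that
$|e_j|_\eps\le2^{1-j}\tau$ and $|(v_j,\zeta_j)|_\eps\le4C_1\tau$. The sequence
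therefore converges to a solution of \eqref{main}. For a compact family of data a
single $\eps$ can be used. The iterates are then continuous in the parameter and
converge uniformly, which proves point~2.

It remains to prove point~1. We already know that $v\in\cE^{0,q}$. Summing
\eqref{Teps} over $j$ gives $v=I_\eps V+Sf$ with $V\in\cX$ and
$f\in\cW^{-1,q}$. Equation \eqref{main} becomes
\begin{equation}\label{boot}
f=e+\zeta-\cP I_\eps V-\cR f-\{F(u+v)-F(u)\}.
\end{equation}
The fields $\zeta$ and $I_\eps V$ are smooth, and $\cR f\in L^q$. Suppose
$s\ge1$, so that $\langle u\rangle$ is bounded and $e\in L^q$. If
$v\in\cE^{0,p}$ with $n<p\le2q$, then \eqref{boot} gives $f\in L^{p/2}$, hence
$v\in\cE^{1,p/2}$. By Sobolev's inequality $v\in\cE^{0,p_1}$ for every finite
$p_1$ with $1/p_1\ge2/p-1/n$. This step doubles $1/n-1/p$, so finitely many steps
lead to $p=2q$ and to $v\in\cE^{1,q}$.

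Suppose now that $v\in\cE^{j,q}$ and $f\in\cW^{j-1,q}$ with $1\le j<s$. The space
$W^{j,q}$ is an algebra, stable under composition with smooth functions. After
extending $u$ to a neighbourhood of $\overline\Omega$ we see that the term in
braces lies in $\cW^{j,q}$. Thus $f\in\cW^{j,q}$ and $v\in\cE^{j+1,q}$, and
induction completes the proof.
\end{proof}

\section{Compact boundaries}\label{Sbdry}

We now pass below the critical exponent. Let $U$ be a relatively compact open
neighbourhood of $\partial\Omega\ne\emptyset$, and let $M'=\Omega\cup U$. We keep
the notation $\cK$ and $Z$ of the previous section.

\begin{theorem}\label{Tglue}
Let $u_0\in E^n(M')$ be $\lambda$-elliptic and vacuum. There is a function
$\eta$, with $\eta(\delta)\to0$ as $\delta\to0$, such that the following holds
for all sufficiently small $\delta>0$. If $u$ is $\lambda$-elliptic and vacuum on
$U$, and
\begin{equation}\label{close}
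\|u-u_0\|_{E^{n-1}(U)}\le\delta ,
\end{equation}
then there are $6\lambda$-elliptic data $\hat u\in E^{n-1}(M')$ with
\[
\hat u=u\ \text{ on }U\setminus\Omega,\qquad \cC(\hat u)\in Z,\qquad
\|\hat u-u_0\|_{E^{n-1}(M')}\le\eta(\delta).
\]
In particular $\hat u$ is vacuum if $u_0$ has no KIDs on $\Omega$. If $u$ is
smooth, $\hat u$ can be chosen smooth. If $\langle u_0\rangle$ is bounded, one
can take $\eta(\delta)=C\delta$.
\end{theorem}

\begin{remark}
To glue two solutions across $\Omega$, let $u$ equal the first near some
components of $\partial\Omega$ and the second near the others. For $n=3$,
condition \eqref{close} is closeness in $H^1\times L^2$. For exponents below two
the term $F(u)$ need not be integrable, so the theorem then covers the whole
range of exponents for which Lemma~\ref{Lsemi} defines the equations.
\end{remark}

Let $x$ be the signed distance from $\partial\Omega$, positive in $\Omega$. Put
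$\Omega_t=\{x>t\}$ and $\Sigma_t=\partial\Omega_t$. We shall work on a domain
$\Omega_t$ which depends on $u$, so we first check uniformity in $t$.

Take a vector field equal to $Dx$ near $\partial\Omega$ and supported in a thin
collar, contained in $U$ and disjoint from the supports of the elements of $Z$.
Its flow $\psi_t$ maps $\Omega$ onto $\Omega_t$ for small $t$. Pull back $h$,
$\kappa$ and the components of $\cC$ as the tensor densities they are. This
operation commutes with $\cC$ and fixes $Z$. It is bounded on all our spaces,
together with its inverse, uniformly in $t$. Moreover $\psi_t^*u_0\to u_0$ in
$E^n(\Omega)$ as $t\to0$. Applying Theorem~\ref{Tdef} to the pulled-back data,
with $10\lambda$ in place of $\lambda$, we obtain $t_0>0$ such that:
\begin{itemize}
\item[$(*)$] for $0\le t\le t_0$, Theorem~\ref{Tdef} holds on $\Omega_t$ for
$5\lambda$-elliptic data, with the same $Z$ and with constants independent of
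$t$.
\end{itemize}

\begin{lemma}\label{Lslice}
Under the hypotheses of Theorem~\ref{Tglue} there are $t\in(0,t_0)$ and
$4\lambda$-elliptic data $\bar u\in E^{n-1}(M')$ such that $\bar u=u$ outside
$\Omega_t$, the distribution $\cC(\bar u)$ is supported in $\overline\Omega_t$,
and
\begin{equation}\label{prep}
\|\bar u-u_0\|_{E^n(\Omega_t)}+\|\cC(\bar u)\|_{-1,n}\le\eta(\delta),
\end{equation}
with $\eta$ as in that theorem. If $u$ is smooth, one can take $\bar u$ smooth
and $\cC(\bar u)\in C_c^\infty(\Omega_t)$.
\end{lemma}

\begin{proof}
Write $u-u_0=(k,\ell)$ and $G=F(u)-F(u_0)\in L^1(U)$, so that
$\cP(k,\ell)+G=0$ on $U$. For almost every $t\in(t_0/2,t_0)$ the following hold:
the trace of $k$ on $\Sigma_t$ is its restriction and lies in
$W^{1,n-1}(\Sigma_t)$; the trace of $h$ is $\lambda$-elliptic; and $t$ is a
Lebesgue point of the map $t\mapsto(Dk,\ell)|_{\Sigma_t}$, viewed as taking
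values in $L^{n-1}(\partial\Omega)$. By Fubini's theorem we can choose such a $t$
with
\begin{equation}\label{good}
\|(k,Dk,\ell)\|_{L^{n-1}(\Sigma_t)}\le C\delta .
\end{equation}

\emph{The flux through $\Sigma_t$.} Let $\xi=(N,Y)\in C_c^\infty(M')$. Let
$\beta_s$ equal one for $x\le t-s$, vanish for $x\ge t$, and be linear in $x$ in
between. We test the equation on $U$ with $\beta_s\xi$ and let $s\to0$, obtaining
\begin{equation}\label{green}
\int_{M'\setminus\Omega_t}\big(-D_jk^{ij}D_iN-\ell^{ij}D_jY_i+G\cdot\xi\big)
=-\int_{\Sigma_t}\big(ND_jk^{ij}+Y_j\ell^{ij}\big)D_ix .
\end{equation}
The trace operator maps $W^{1,n'}(\Omega_t)$ into $L^{(n-1)/(n-2)}(\Sigma_t)$,
and $(n-1)/(n-2)$ is the exponent conjugate to $n-1$. By \eqref{good}, the
right-hand side of \eqref{green} is therefore at most
$C\delta\|\xi\|_{W^{1,n'}(\Omega_t)}$ in absolute value.

\emph{Extension of the metric.} There is an extension operator
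$\Ext:W^{1,n-1}(\Sigma_t)\to W^{1,n}(\Omega_t)$, bounded uniformly in $t$. We
recall why. In the half-space model let $\Ext f(\cdot,s)$ be the mollification of
$f$ at scale $s$. With $\mathcal M$ the maximal function on $\R^{n-1}$,
\[
|\partial\Ext f(y,s)|\le C\min\big\{\mathcal M(\partial f)(y),\
s^{-1}\|\partial f\|_{L^{n-1}}\big\}.
\]
Integration in $s$ gives
$\int_0^\infty|\partial\Ext f|^n\,ds\le
C\|\partial f\|_{L^{n-1}}\mathcal M(\partial f)^{n-1}$. Since $n-1>1$, the
maximal theorem yields $\|\partial\Ext f\|_{L^n}\le C\|\partial f\|_{L^{n-1}}$.
The general case follows with cut-offs and charts.

Let $k'=\Ext(k|_{\Sigma_t})$, so that $\|k'\|_{W^{1,n}}\le C\delta$. Define
\[
\bar u=u\ \text{ on }M'\setminus\Omega_t,\qquad
\bar u=(\Pi_\lambda(h_0+k'),\kappa_0)\ \text{ on }\Omega_t .
\]
The two traces of the metric component agree, because $\Pi_\lambda$ fixes
$h|_{\Sigma_t}$. Thus $\bar u$ belongs to $E^{n-1}(M')$ and is
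$2\lambda$-elliptic. On $\Omega_t$ write $\bar u-u_0=(\bar k,0)$, and let
$m=\min(1,|k'|)$. Since $\Pi_\lambda(h_0)=h_0$, the chain rule and
Lemma~\ref{Lsemi} give
\begin{gather*}
|\bar k|\le Cm,\qquad |D\bar k|\le C\big(|Dk'|+m\langle u_0\rangle\big),\\
|F(\bar u)-F(u_0)|\le C\big(|D\bar k|^2+|D\bar k|\langle u_0\rangle
+m\langle u_0\rangle^2\big).
\end{gather*}
Now $m\le1$, $\|m\|_{L^n}\le C\delta$, and $\langle u_0\rangle\in L^n$ is fixed.
It follows that
\begin{equation}\label{inner}
\|\bar k\|_{W^{1,n}(\Omega_t)}+\|F(\bar u)-F(u_0)\|_{L^{n/2}(\Omega_t)}\to0
\end{equation}
as $\delta\to0$, uniformly in $u$ and $t$. The left-hand side is $O(\delta)$ if
$\langle u_0\rangle$ is bounded.

Since $\cC(u_0)=0$, the number $\langle\cC(\bar u),\xi\rangle$ is the sum of
\eqref{green} and of
\[
\int_{\Omega_t}\big(-D_j\bar k^{ij}D_iN+(F(\bar u)-F(u_0))\cdot\xi\big).
\]
So $\cC(\bar u)$ is supported in $\overline\Omega_t$, and \eqref{prep} follows
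from \eqref{inner}, \eqref{sob} and the bound on the flux.

\emph{Smooth data.} If $u$ is smooth, $\bar u$ belongs to $E^n(\Omega_{t'})$ for
$0<t'<t$. For $t'$ close enough to $t$, replacing $\Omega_t$ by $\Omega_{t'}$
increases the left-hand side of \eqref{prep} by at most $\delta$. Let $u_j$ be
smooth $4\lambda$-elliptic data converging to $\bar u$ in $E^n(\Omega_{t'})$. Let
$\chi\in C_c^\infty(\Omega_{t'})$, $0\le\chi\le1$, equal one near
$\overline\Omega_t$. The data $\bar u_j=\chi u_j+(1-\chi)\bar u$ are smooth,
$4\lambda$-elliptic, and vacuum outside the support of $\chi$. By
Lemma~\ref{Lcont}, $\cC(\bar u_j)\to\cC(\bar u)$ in $W^{-1,n}$. We replace
$(t,\bar u)$ by $(t',\bar u_j)$ with $j$ large, and $\eta$ by $\eta+2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tglue}]
By $(*)$ and \eqref{prep}, Theorem~\ref{Tdef} applies on $\Omega_t$ to $\bar u$
with $e=-\cC(\bar u)$. It gives $v$, supported in $\overline\Omega_t$, with
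$\cC(\bar u+v)\in Z$ and $\|v\|_\cX\le C\eta(\delta)$. We put $\hat u=\bar u+v$
and enlarge $\eta$ to $C(\eta+\delta)$. For small $\delta$ the bound on $v$ makes
$\hat u$ $6\lambda$-elliptic. Smoothness follows from point~1 of
Theorem~\ref{Tdef}.
\end{proof}

\section{Asymptotically flat initial data}\label{Saf}

In this section $n=3$, $\Lambda=0$, $b$ is the Euclidean metric, $r=|x|$, and
$u_0=(b^{-1},0)$. Then $P_{u_0}=\cP$. On any domain, $\cK$ is the ten-dimensional
space of pairs $(N,Y)$ with $N$ affine and $Y$ a Euclidean Killing field.

\begin{defi}
A \emph{finite-energy end} is a set of vacuum data on $\{r>R_0\}\subset\R^3$,
$\lambda$-elliptic for some $\lambda$, such that
\begin{equation}\label{energy}
\int_{r>R_0}\big(r^{-2}|g-b|^2+|\partial g|^2+|K|^2\big)<\infty .
\end{equation}
\end{defi}

By Hardy's inequality, finiteness of the first term follows from that of the
second after a linear change of coordinates. The ends considered
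in~\cite[Theorem~8.1]{CD} and~\cite[Theorem~1.6]{MOT} have finite energy. The
same condition is used, with $K=0$, in~\cite{LeF}.

Call a smooth radial function $\varphi$ a \emph{profile} if it vanishes near the
origin and equals one near infinity. For $w=(k,\ell)$ define the \emph{charge}
$Q_\varphi(w)\in\cK^*$ by
\[
Q_\varphi(w)\xi=\int\big(N\partial_jk^{ij}-k^{ij}\partial_jN+Y_j\ell^{ij}\big)
\partial_i\varphi,\qquad \xi=(N,Y)\in\cK .
\]
The divergence of the vector field in brackets is $\xi\cdot\cP w$. For two
profiles we therefore have
\begin{equation}\label{balance}
\langle\cC(u),(\varphi_1-\varphi_2)\xi\rangle
=Q_{\varphi_2}(u-u_0)\xi-Q_{\varphi_1}(u-u_0)\xi
+\int(\varphi_1-\varphi_2)\,\xi\cdot F(u).
\end{equation}
In particular the charge of a solution of $\cP w=0$ does not depend on the
profile.

Let $u$ be a finite-energy end. Then $F(u)$ is integrable, so \eqref{balance}
shows that $Q_{\varphi(\cdot/R)}(u-u_0)\xi$ has a limit as $R\to\infty$ for each
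constant $\xi$, independent of $\varphi$. We write this limit as
$-16\pi\mathsf EN+8\pi\mathsf P\cdot Y$. The pair $(\mathsf E,\mathsf P)$ is the
ADM four-momentum, computed with radially averaged surface integrals. Indeed, our
integrand differs from the usual one by $O(r^{-1}|g-b|(|\partial g|+|K|))$, which
is integrable. Let $Q_*\in\cK^*$ equal this limit on constant KIDs, and vanish on
the KIDs which are homogeneous of degree one.

Put $\sigma=1/R$ and $u_R(x)=(h(Rx),R\kappa(Rx))$. These data are vacuum and
$\lambda$-elliptic.

\begin{lemma}\label{Lscale}
For any fixed annulus $\bA$ with closure in $\R^3\setminus\{0\}$ and any profile
$\varphi$, as $R\to\infty$,
\[
\|u_R-u_0\|_{E^2(\bA)}^2=o(\sigma),\qquad
Q_\varphi(u_R-u_0)=\sigma Q_*+o(\sigma).
\]
\end{lemma}

\begin{proof}
The first quantity is bounded by $C\sigma$ times the integral \eqref{energy}
taken over $R\bA$, and that integral tends to zero. If $\xi$ is homogeneous of
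degree $j\in\{0,1\}$, a change of variables gives
$Q_\varphi(u_R-u_0)\xi=\sigma^{1+j}Q_{\varphi(\cdot/R)}(u-u_0)\xi$. This settles
the case $j=0$. For $j=1$, \eqref{balance} and dominated convergence give
\[
|Q_{\varphi(\cdot/R)}(u-u_0)\xi|\le C+C\int_{R_0<r<CR}r\,|F(u)|=o(R).\qedhere
\]
\end{proof}

Fix $0<r_1<r_2$ and let $\bA=\{r_1/2<r<2r_2\}$. Adapting the terminology
of~\cite{CD}, we call \emph{reference family at $Q_*$} a family of smooth vacuum
data $u_{Q,\sigma}$ on $\overline\bA$ with the following properties. It is
defined for small $\sigma>0$ and for $Q$ in a closed ball $\mathbb B$ about
$Q_*$. It is continuous in $Q$ for the $C^2$ norm, and
\begin{equation}\label{ref}
u_{Q,\sigma}=u_0+\sigma w_Q+O(\sigma^2)\quad\text{in }C^2(\overline\bA),
\end{equation}
uniformly in $Q$. Here $w_Q$ is a continuous family of solutions of $\cP w_Q=0$,
and $w_Q$ has charge $Q$.

\begin{prop}\label{Pmatch}
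Let $u$ be a finite-energy end and let $u_{Q,\sigma}$ be a reference family at
$Q_*$. For all large $R$ there are $Q_R\in\mathbb B$ and $6\lambda$-elliptic
vacuum data $\hat u\in E^2(\bA)$ with
\[
\hat u=u_R\ \text{ for }r\le r_1,\qquad
\hat u=u_{Q_R,\sigma}\ \text{ for }r\ge r_2 .
\]
As $R\to\infty$ we have $Q_R\to Q_*$ and
$\|\hat u-u_0\|_{E^2(\bA)}^2=o(\sigma)$. If $u$ is smooth, $\hat u$ can be chosen
smooth. The same holds with the inner and outer regions interchanged.
\end{prop}

\begin{proof}
Let $\Omega=\{r_1<r<r_2\}$, and let $U$ be $\bA$ with the closed middle third of
$\Omega$ removed. Apply Lemma~\ref{Lslice} to the data equal to $u_R$ on the
inner component of $U$ and to $u_0$ on the outer one, with
\[
\delta=\|u_R-u_0\|_{E^2(\bA)}+\sigma .
\]
By Lemma~\ref{Lscale}, $\delta^2=o(\sigma)$. We obtain $t$ and $\bar u$
satisfying \eqref{prep} with $\eta=C\delta$. Let $\chi$ be a smooth function
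equal to zero on the inner component of $U$ and to one on the outer one. Set
\[
\bar u_Q=\bar u+\chi\,(u_{Q,\sigma}-u_0).
\]
For large $R$ these data are $5\lambda$-elliptic. They are vacuum outside
$\overline\Omega_t$, and by \eqref{ref} they satisfy \eqref{prep} with
$\eta=C\delta$, uniformly in $Q$. By $(*)$ and Theorem~\ref{Tdef} there are
corrections $v_Q$, supported in $\overline\Omega_t$, such that
$\hat u_Q=\bar u_Q+v_Q$ satisfies
\[
\cC(\hat u_Q)=\zeta_Q\in Z,\qquad \|\hat u_Q-u_0\|_{E^2(\bA)}\le C\delta .
\]
The map $Q\mapsto\zeta_Q$ is continuous, and $\hat u_Q$ is smooth if $u$ is.

Choose profiles $\varphi_1$ and $\varphi_2$ whose gradients are supported in
$\{r_1/2<r<r_1\}$ and $\{r_2<r<2r_2\}$ respectively. Then
$\varphi_1-\varphi_2=1$ on $\Omega$. Since $F$ is homogeneous quadratic,
$\|F(\hat u_Q)\|_{L^1(\bA)}\le C\delta^2=o(\sigma)$. Equations \eqref{balance}
and \eqref{ref}, with Lemma~\ref{Lscale}, give
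\[
\sigma^{-1}\langle\zeta_Q,\cdot\rangle=Q-Q_*+o(1)\quad\text{in }\cK^*,
\]
uniformly on $\mathbb B$. For large $R$ the continuous map
$Q\mapsto Q-\sigma^{-1}\langle\zeta_Q,\cdot\rangle$ thus sends $\mathbb B$ into
itself. By Brouwer's theorem it has a fixed point $Q_R$, and $Q_R=Q_*+o(1)$. At
this point $\zeta_{Q_R}$ annihilates $\cK$, and hence vanishes by the choice of
$Z$. Interchanging the two regions only changes the sign of the charge
difference.
\end{proof}

\section{Applications}

The first two applications use the notation of Section~\ref{Saf}, and the
reference families constructed in Appendix~\ref{Aref}.

\subsection{Kerr ends}

\begin{theorem}\label{Tkerr}
Let $(g,K)$ be a finite-energy end with $|\mathsf E|>|\mathsf P|$, and let
$\gamma>1$. For every sufficiently large $R$ there is a finite-energy end
$(\hat g_R,\hat K_R)$ which equals $(g,K)$ for $r\le R$, and which equals the
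data induced on a slice of a Kerr metric for $r\ge\gamma R$. It can be chosen
smooth if $(g,K)$ is smooth. The metrics $\hat g_R$ are elliptic uniformly in
$R$. As $R\to\infty$ their ADM four-momenta converge to $(\mathsf E,\mathsf P)$,
and
\[
\int\big(r^{-2}|\hat g_R-g|^2+|\partial(\hat g_R-g)|^2+|\hat K_R-K|^2\big)\to0 .
\]
\end{theorem}

\begin{remark}
The angular momentum and centre of mass of $(g,K)$ need not exist. The rotation
parameter and the centre of the Kerr metric are $o(R)$, and we do not claim that
they converge, nor that the Kerr metric is subextremal.
\end{remark}

\begin{proof}
Apply Proposition~\ref{Pmatch} with $r_1=1$, $r_2=\gamma$ and the Kerr family of
Lemma~\ref{Lkerr}. Continue $\hat u$ by $u_R$ inwards and by the Kerr data
outwards, and undo the scaling. The four-momenta converge because $Q_R\to Q_*$.
Before rescaling, the energy \eqref{energy} of the glued data is $o(\sigma)$ in
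$\bA$ and $O(\sigma^2)$ beyond $\bA$. After rescaling, their energy in $\{r>R\}$
is therefore $o(1)$. The same is true of $(g,K)$, and the last claim follows.
\end{proof}

\subsection{Gluing two asymptotically flat ends}

Proposition~\ref{Pmatch} replaces rough data by smooth data with nearly the same
charges. This allows results proved at higher regularity to be transferred to the
energy class.

\begin{theorem}\label{Tfree}
Let $u^{\rm in}$ and $u^{\rm out}$ be finite-energy ends with
\[
\mathsf E^{\rm out}-\mathsf E^{\rm in}>|\mathsf P^{\rm out}-\mathsf P^{\rm in}| .
\]
For every sufficiently large $R$ there is a finite-energy end equal to
$u^{\rm in}$ for $r\le R/4$ and to $u^{\rm out}$ for $r\ge128R$. In particular
any finite-energy end can be glued to the Schwarzschild end of any mass
$m>\mathsf E+|\mathsf P|$.
\end{theorem}

\begin{proof}
We use \cite[Theorem~1.7]{MOT} with $s=2$, which states the following. Consider
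vacuum data on $\{1<r<2\}$ and on $\{32<r<64\}$. Let $(\Delta E,\Delta P,\Delta
C,\Delta J)$ be the difference, outer minus inner, of their averaged linear
charges. Let $\mathcal N$ be the sum of their squared distances to the flat data
in $H^2\times H^1$. For each $\Gamma>1$ there are $\eps_o,\mu_o>0$ such that, if
\begin{gather*}
|\Delta P|<\Delta E<\eps_o^2,\qquad
\Delta E<\Gamma\sqrt{(\Delta E)^2-|\Delta P|^2},\\
|\Delta C|+|\Delta J|<\mu_o\Delta E,\qquad \mathcal N<\mu_o\Delta E,
\end{gather*}
then the two sets of data extend to vacuum data on $\{1<r<64\}$ whose squared
distance to the flat data is $O(\Delta E)$.

Take from Lemma~\ref{Lany} reference families at $Q_*^{\rm in}$ and
$Q_*^{\rm out}$, defined on $\{1/8\le r\le256\}$. By Proposition~\ref{Pmatch} we
glue $u^{\rm in}_R$, lying inside, to a member of the first across
$\{1/4<r<1/2\}$. Likewise we glue $u^{\rm out}_R$, lying outside, to a member of
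the second across $\{64<r<128\}$. The charges of~\cite{MOT} agree with ours to
first order, up to constant factors. By \eqref{ref}, the two members satisfy
\[
(\Delta E,\Delta P)=8\pi\sigma(\mathsf E^{\rm out}-\mathsf E^{\rm in},
\mathsf P^{\rm out}-\mathsf P^{\rm in})+o(\sigma),\quad
|\Delta C|+|\Delta J|=o(\sigma),\quad \mathcal N=O(\sigma^2).
\]
The quoted theorem thus joins them for a suitable fixed $\Gamma$ and all large
$R$. It remains to undo the scaling.
\end{proof}

\subsection{Approximation by smooth initial data}

\begin{cor}
Let $M$ be closed and connected, $n\ge3$, and let $u_0\in E^n(M)$ be
$\lambda$-elliptic and vacuum, with $\cK=\{0\}$. Then $u_0$ is a limit in $E^n$
of smooth $4\lambda$-elliptic vacuum data.
\end{cor}

\begin{proof}
Let $u_j\to u_0$ in $E^n$, with $u_j$ smooth and $2\lambda$-elliptic. By
Lemma~\ref{Lcont}, $\cC(u_j)\to0$ in $W^{-1,n}$. Apply Theorem~\ref{Tdef},
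including point~1, to $u_j$ with $e=-\cC(u_j)$.
\end{proof}

\appendix
\section{A parametrix and smoothing operators}\label{Apar}

We prove Lemma~\ref{Lpar}. Choose finitely many charts, coordinate boxes
$O_\alpha\subset\Omega$, and smooth functions $\chi_\alpha$ with
$\sum\chi_\alpha=1$ near $\overline\Omega$ and
$\operatorname{supp}\chi_\alpha\cap\overline\Omega\subset\overline O_\alpha$. In
a boundary chart we arrange that $\Omega=\{x^n>0\}$ and that one face of
$O_\alpha$ lies in $\{x^n=0\}$. The support of $\chi_\alpha$ avoids all other
faces.

For a box $O$ and $\phi\in C_c^\infty(O)$ of integral one, supported in a ball
contained in $O$, Bogovski\u\i's operator $\cB$ satisfies
\[
\partial_j(\cB f)^j=f-\langle f,1\rangle\phi .
\]
It is a pseudodifferential operator of order $-1$. For all $s\in\R$ and
$1<p<\infty$ it maps elements of $W^{s,p}(\R^n)$ supported in $\overline O$
boundedly to elements of $W^{s+1,p}(\R^n)$ supported in $\overline O$; see
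\cite[Section~3]{CM}. For $e=(e_0,e^i)$ supported in $\overline O$, put
\[
a^{ij}=(\cB e^i)^j,\qquad c^{ijl}=\big(\cB(a^{ij}-a^{ji})\big)^l ,
\]
and define $S_Oe=(k,\ell)$ as follows: $k^{ij}$ is the symmetric part of
$(\cB(\cB e_0)^i)^j$, and
\[
\ell^{ij}=\tfrac12(a^{ij}+a^{ji})+\tfrac12\partial_l(c^{ilj}+c^{jli}).
\]
The last formula is Belinfante's symmetrisation. Write $\equiv$ for equality
modulo operators of finite rank with smooth range. Then
$\partial_i\partial_jk^{ij}\equiv e_0$. Since $c^{jli}$ is antisymmetric in $j$
and $l$,
\[
\partial_j\ell^{ij}\equiv\tfrac12\partial_j(a^{ij}+a^{ji})
+\tfrac12\partial_l(a^{il}-a^{li})=\partial_ja^{ij}\equiv e^i .
\]
The map $e\mapsto k$ gains two derivatives, and $e\mapsto\ell$ gains one. In each
chart $\cP$ differs from its Euclidean version by terms of lower order with
smooth coefficients. Hence $Se=\sum_\alpha S_{O_\alpha}(\chi_\alpha e)$ has the
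stated properties.

Let $\theta\in C_c^\infty(\{x^n>0\})$ have integral one, and let
$\theta_\eps=\eps^{-n}\theta(\cdot/\eps)$. Set
$I_\eps v=\sum_\alpha\theta_\eps*(\chi_\alpha v)$, each convolution being taken
in the corresponding chart. For small $\eps$ this is smooth and compactly
supported in $\Omega$. The first two bounds in \eqref{moll} follow from Young's
inequality. The third follows from
$\|f-\theta_\eps*f\|_{W^{s-1,n}}\le C\eps\|f\|_{W^{s,n}}$ with $s=0,1$.

\section{Reference families}\label{Aref}

The first lemma is a version of the parametrisation of the Kerr family by its
charges; compare \cite[Appendix~F]{CD} and \cite[Appendix~A]{MOT}.

\begin{lemma}\label{Lkerr}
If $|\mathsf E|>|\mathsf P|$, there is a reference family at $Q_*$ consisting of
Kerr data. These are defined on $\{r\ge r_1/2\}$, and satisfy
$r|h-b^{-1}|+r^2(|\partial h|+|\kappa|)\le C\sigma$ there.
\end{lemma}

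\begin{proof}
Let $\mathbf g_0$ be the Minkowski metric, and let $(y^0,\vec y)$ be obtained
from $(x^0,\vec x)$ by a boost of velocity $\vec V$. Put
$\vec z=\vec y-\vec c$. The Kerr metric of mass $\sigma m$ and rotation vector
$\vec a$ has the Kerr--Schild form $\mathbf g_0+\sigma\mathbf k$, where
\[
\mathbf k=\frac{2m\varrho^3}{\varrho^4+(\vec a\cdot\vec z)^2}\,
\vartheta\otimes\vartheta,\qquad
\vartheta=dy^0+\frac{\varrho^2\vec z+\varrho\,\vec z\times\vec a
+(\vec a\cdot\vec z)\vec a}{\varrho(\varrho^2+|\vec a|^2)}\cdot d\vec y .
\]
Here $\varrho$ is the positive root of
$\varrho^4-(|\vec z|^2-|\vec a|^2)\varrho^2=(\vec a\cdot\vec z)^2$. The tensor
$\mathbf k$ is smooth in all variables and parameters where $|\vec z|>|\vec a|$.
On $\{x^0=0\}$ we have $|\vec y|\ge|\vec x|$, so this region contains
$\{x^0=0,\ r\ge r_1/2\}$ if $|\vec a|,|\vec c|\le r_1/8$. For parameters in a
compact set and small $\sigma$ this slice is spacelike. Its data obey the stated
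bounds and have an expansion $u_0+\sigma w+O(\sigma^2)$ with $\cP w=0$.

The tensor $\mathbf k$ solves the linearised Einstein equations. If we cut it off
in a timelike tube about $\{\vec z=0\}$, its linearised Einstein tensor becomes a
conserved symmetric tensor supported in the tube. On the slice, the time
components of that tensor are constant multiples of the components of $\cP$
applied to the cut-off data. The charge of $w$ therefore consists of the total
four-momentum and angular momentum tensor of the conserved tensor, and these
transform in the usual way under Poincar\'e transformations. In the frame $y$
they take the standard values: energy $m$, zero momentum, mass moment $m\vec c$
and angular momentum $m\vec a$.

The four-momentum thus determines $m\ne0$ and $\vec V$ continuously, and the
remaining six charges then determine $\vec c$ and $\vec a$ continuously. Under
this correspondence $Q_*$ has $\vec a=\vec c=0$. We restrict to a small ball
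about $Q_*$ and use the charge as parameter.
\end{proof}

\begin{lemma}\label{Lany}
On any annulus $\bA$ there is a reference family at every point of $\cK^*$.
\end{lemma}

\begin{proof}
For compactly supported $e=(e_0,e^i)$ on $\R^3$ let $W^i=\Delta^{-1}e^i$, where
$\Delta^{-1}$ is the Newtonian potential, and put
\[
\mathcal Ge=\big(b^{ij}\Delta^{-1}e_0,\
\partial^iW^j+\partial^jW^i-b^{ij}\partial_lW^l\big).
\]
Then $\cP\mathcal Ge=e$. Choose smooth fields $z_Q$, linear in $Q$ and supported
in $\{r<r_1/4\}$, with $\langle z_Q,\xi\rangle=Q\xi$ for $\xi\in\cK$. On $\bA$
the field $w_Q=\mathcal Gz_Q$ solves $\cP w_Q=0$ and has charge $Q$. Let
$\chi\in C_c^\infty(\R^3)$ equal one near $\overline\bA$. For bounded $Q$ and
small $\sigma$, the equation
\[
w=\sigma w_Q-\mathcal G\big(\chi F(u_0+w)\big)
\]
is solved by contraction in $C^{3,1/2}\times C^{2,1/2}$ on a closed ball
containing the support of $\chi$, because $F$ is quadratic. The solution is
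continuous in $Q$ and equals $\sigma w_Q+O(\sigma^2)$. It is smooth by Schauder
estimates, since the right-hand side gains one derivative. Finally
$\cC(u_0+w)=0$ on $\overline\bA$, so we can take $u_{Q,\sigma}=u_0+w$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} J.~Bourgain and H.~Brezis, \emph{On the equation
$\operatorname{div}Y=f$ and application to control of phases}, J. Amer. Math.
Soc. \textbf{16} (2003), 393--426.
\bibitem{CCN} P.T.~Chru\'sciel, A.~Cogo and A.~N\"utzi, \emph{A
Bogovski\u\i-type operator for Corvino--Schoen hyperbolic gluing},
arXiv:2409.07502.
\bibitem{CCI} P.T.~Chru\'sciel, J.~Corvino and J.~Isenberg, \emph{Construction of
$N$-body initial data sets in general relativity}, Comm. Math. Phys.
\textbf{304} (2011), 637--647.
\bibitem{CD} P.T.~Chru\'sciel and E.~Delay, \emph{On mapping properties of the
general relativistic constraints operator in weighted function spaces, with
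applications}, M\'em. Soc. Math. France \textbf{94} (2003).
\bibitem{CD2} P.T.~Chru\'sciel and E.~Delay, \emph{Manifold structures for sets
of solutions of the general relativistic constraint equations}, J. Geom. Phys.
\textbf{51} (2004), 442--472.
\bibitem{Cor} J.~Corvino, \emph{Scalar curvature deformation and a gluing
construction for the Einstein constraint equations}, Comm. Math. Phys.
\textbf{214} (2000), 137--189.
\bibitem{CS} J.~Corvino and R.~Schoen, \emph{On the asymptotics for the vacuum
Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006),
185--217.
\bibitem{CM} M.~Costabel and A.~McIntosh, \emph{On Bogovski\u\i\ and regularized
Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math.
Z. \textbf{265} (2010), 297--320.
\bibitem{CR} S.~Czimek and I.~Rodnianski, \emph{Obstruction-free gluing for the
Einstein equations}, arXiv:2210.09663.
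\bibitem{GT} R.~Geroch and J.~Traschen, \emph{Strings and other distributional
sources in general relativity}, Phys. Rev. D \textbf{36} (1987), 1017--1031.
\bibitem{GH} M.~Graf and E.~Hafemann, \emph{Coordinate isoperimetric mass and a
positive mass theorem for distributional scalar curvature}, arXiv:2610.08615.
\bibitem{Gra} L.M.~Graves, \emph{Some mapping theorems}, Duke Math. J.
\textbf{17} (1950), 111--114.
\bibitem{IMOT} P.~Isett, Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Integral formulas for
under/overdetermined differential operators via recovery on curves and the
finite-dimensional cokernel condition I: General theory}, arXiv:2509.04617.
\bibitem{LL} L.D.~Landau and E.M.~Lifshitz, \emph{The classical theory of
fields}, fourth edition, Pergamon Press, 1975.
\bibitem{LLS} M.-C.~Lee, F.~Litzinger and M.~Simon, \emph{Spaces with
distributional scalar curvature bounded from below: Optimal regularity and
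positive mass}, arXiv:2606.23272.
\bibitem{LeF} P.G.~LeFloch, \emph{The positive mass theorem under integral decay
and weak regularity}, arXiv:2611.41867.
\bibitem{Luc} S.~Luckhaus, \emph{Partial H\"older continuity for minima of
certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J.
\textbf{37} (1988), 349--367.
\bibitem{MOT} Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Initial data gluing in the
asymptotically flat regime via solution operators with prescribed support
properties}, arXiv:2308.13031.
\bibitem{Mic} E.~Michael, \emph{Continuous selections. I}, Ann. of Math.
\textbf{63} (1956), 361--382.
\end{thebibliography}
\end{document}
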